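\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conja}{Conjecture A}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}\def\K{{\mathbb K}}
\def\Qb{\overline{\mathbb Q}}\def\HH{{\mathfrak H}}\def\PP{\widehat{\mathcal P}}
\def\GL{\operatorname{GL}}\def\SL{\operatorname{SL}}\def\U{\operatorname{U}}
\def\Sym{\operatorname{Sym}}
\def\<{\langle}\def\>{\rangle}

\title{Central derivatives of $L$-functions for $\GL_n$ as periods, with applications to symmetric powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

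\begin{document}

\begin{abstract}
Deligne's conjecture gives no information on the leading term of an $L$-function whose central value is zero. Kontsevich and Zagier predict that this term is still a period. We prove their prediction for the first derivative of conjugate self-dual cuspidal $L$-functions of regular weight over imaginary quadratic fields. The degree and the level are arbitrary. We assume that there is more than one critical point, and a parity condition which is automatic in odd degree and for symmetric weights. Up to an algebraic number and powers of $\pi$ and of a CM period, the derivative is a single absolutely convergent integral $\int\omega\wedge\overline{\omega'}$ of algebraic differential forms. We apply this to symmetric powers of modular forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a normalized newform of weight $\kappa$. Deligne's conjecture \cite{Del} predicts that each critical value of $L(s,\Sym^n(f))$ is an algebraic multiple of a power of $\pi$ times one of two periods $c^\pm(\Sym^n(f))$. Chen \cite{Che} proved this for all $n$ when $\kappa\geq5$. At the central point the value is often zero for reasons of sign, and the quantity of arithmetic interest is then the derivative.

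Let $\mathcal P$ be the ring of periods of Kontsevich and Zagier. Its elements are the absolutely convergent integrals of algebraic differential forms over semi-algebraic sets, all data being defined over $\Qb$. Put $\PP=\mathcal P[1/\pi]$. The conjectures of Deligne, Beilinson and Scholl \cite{Sch} have the following common consequence, formulated in \cite[Chapter 3]{KZ}.

\begin{conja}
The first non-zero Taylor coefficient of a motivic $L$-function at any integer belongs to $\PP$.
\end{conja}

At a central zero, the basic known case is a simple zero of the $L$-function of an elliptic curve over $\Q$. It is deduced in \cite{KZ} from the Gross--Zagier formula \cite{GZ}. In higher degree, Li and Liu \cite{LL} relate central derivatives for unitary groups in minimal weight to heights of special cycles. Building on their work, Qiu \cite{Qiu} shows that the central derivative is a \emph{quotient} of periods for a class of representations of quasi-split unitary groups with arbitrary finite ramification. His denominators are built from period matrices of Shimura varieties. Since $\PP$ is not expected to be a field, this is weaker than Conjecture A.

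In this paper we obtain periods, with no denominator, in every degree. Here are two consequences for symmetric powers.

\begin{thma}
Let $f$ be a non-CM newform of weight $\kappa\geq4$ with trivial nebentypus. Let $n$ be odd and put $m=\frac{n(\kappa-1)+1}{2}$. Assume $L(m,\Sym^n(f))=0$. Then for every odd quadratic Dirichlet character $\eta$ we have
\[
L'(m,\Sym^n(f))\cdot L(m,\Sym^n(f)\otimes\eta)\in\PP .
\]
If $\kappa\geq6$ and the second factor is non-zero for some $\eta$, then $L'(m,\Sym^n(f))\cdot c^{-(-1)^m}(\Sym^n(f))\in\PP$.
\end{thma}

The product in Theorem A is the central derivative of the $L$-function of $\Sym^n(f)$ over the imaginary quadratic field attached to $\eta$.

\begin{thmb}
Let $f$ be a non-CM newform of weight $\kappa\geq2$ and $g$ a CM newform of weight $\ell$, both with trivial nebentypus. Let $n$ be even and put $m=\frac{n(\kappa-1)+\ell}{2}$. Assume $|\ell-1-j(\kappa-1)|\geq3$ for $j=0,2,\dots,n$. If $L(m,\Sym^n(f)\times g)=0$, then
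\[
L'(m,\Sym^n(f)\times g)\in\PP .
\]
\end{thmb}

Theorem B applies to the even symmetric powers of any non-CM elliptic curve over $\Q$ once $\ell\geq n+4$. Both theorems follow from a result for $\GL_n$, which we state next.

\subsection{An integral formula for central derivatives}\label{SS:main}

Let $\K\subset\C$ be an imaginary quadratic field with complex conjugation $c$. Let $\Omega_\K$ be a non-zero period of a regular differential on an elliptic curve over $\Qb$ with complex multiplication by $\K$. We write $a\sim b$ if $a\in\Qb^\times\pi^{\Z}\,b$.

Let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_n(\A_\K)$ with $\Pi^c\cong\Pi^\vee$. Assume that $\Pi_\infty$ is induced from characters $(z/\bar z)^{a_i}$ with distinct $a_1,\dots,a_n\in\frac12+\Z$. We call the $a_i$ the weights of $\Pi$. We denote by $L(s,\Pi)$ the finite part of the standard $L$-function, whose center is $s=\frac12$.

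\begin{thm}\label{T:main}
Assume the following conditions:
\begin{itemize}
\item[(1)] $|a_i|\geq\frac32$ for all $i$. Equivalently, $s=\frac12$ is not the only critical point.
\item[(2)] At least one of the following holds:
\begin{itemize}
\item[(a)] $n$ is odd;
\item[(b)] $n$ and $\sum_i(|a_i|+\frac12)$ are even;
\item[(c)] at some prime $p$ which does not split in $\K$, the Langlands parameter of $\Pi_p$ contains an irreducible conjugate-symplectic summand with odd multiplicity.
\end{itemize}
\item[(3)] $L(\frac12,\Pi)=0$.
\end{itemize}
Let $r>\max_i|a_i|+\frac12$ be an integer and put $e=2(r^2-1)-2\sum_i|a_i|$. Then there exist a smooth variety $X$ over $\Qb$ of dimension $r^2$ and forms $\omega,\omega'\in H^0(X,\Omega^{r^2}_{X/\Qb})$ such that
\[
L'(\tfrac12,\Pi)\sim\Omega_\K^{-e}\int_{X(\C)}\omega\wedge\overline{\omega'},
\]
and the integral converges absolutely. In particular, $L'(\frac12,\Pi)\in\PP$.
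\end{thm}

Condition (2) holds if the set of weights is stable under $a\mapsto-a$. It also holds if $\Pi_p$ is square-integrable at one non-split prime.

\begin{rmk}
These results fall short of Conjecture A for $L'(m,\Sym^n(f))$ itself, since the second factor in Theorem A remains. They do not cover odd symmetric powers in weight $2$, CM fields of higher degree, or higher derivatives. We also do not identify our integral with a Beilinson--Bloch height.
\end{rmk}

\subsection{Outline of the proof}

We first add Hecke characters with non-zero central values to $\Pi$, until the set of weights is $\{\pm\frac32,\dots,\pm(r-\frac12)\}$. The resulting isobaric sum $\Sigma$ comes from a holomorphic cusp form $\varphi$ of scalar weight $2r$ on $\U(r-1,r-1)$. The two missing weights $\pm\frac12$ are supplied by a Klingen Eisenstein series on $\U(r,r)$ at $s=\frac12$. The second part of its constant term is governed by
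\[
c_\infty(s)\cdot\frac{L(s,\Sigma)\,\zeta(2s)}{L(s+1,\Sigma)\,\zeta(2s+1)},
\]
and a simple zero of $c_\infty$ cancels the pole of $\zeta(2s)$. If $L(\frac12,\Pi)=0$, this expression vanishes at $s=\frac12$ and the Eisenstein series is a holomorphic modular form. As $2r$ is the canonical weight on $\U(r,r)$, it is a differential form of top degree, and we show that this form is algebraic.

We then take two such series whose inducing sections have disjoint supports. Their inner product converges without regularization. The Maass--Selberg relation evaluates it as $\<\varphi,\varphi\>L'(\frac12,\Sigma)/L(\frac32,\Sigma)$. Finally, the algebraicity of the critical value at $s=\frac32$ cancels the denominator against $\<\varphi,\varphi\>$.

Several ideas are borrowed. Enlarging a representation by auxiliary isobaric summands, so as to reach a convenient infinity type, is the device used throughout \cite{Che}. The relation between Eisenstein series, mixed motives and derivatives of $L$-functions goes back to Harder \cite{Har}. Skinner and Urban \cite{SU} used central vanishing to produce holomorphic Klingen Eisenstein series, in order to construct Selmer classes. The proof of algebraicity by separating Hecke eigenvalues is due to Harris \cite{Ha84}. Integrals of the shape $\int\omega\wedge\overline{\omega'}$ are studied in general by Brown and Dupont \cite{BD}.

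In \S\,\ref{S:aux} we construct $\Sigma$ and its descent. In \S\,\ref{S:forms} we collect facts on arithmetic Hermitian modular forms. The Eisenstein series are studied in \S\,\ref{S:Eis}. Theorem \ref{T:main} is proved in \S\,\ref{S:proof}, and Theorems A and B in \S\,\ref{S:app}.

\subsection{Notations}

Let $\A$ be the ring of adeles of $\Q$ and $\A_f$ its finite part. Let $|\ |$ be the idelic norm of $\K$ and $\eta$ the quadratic character of $\K/\Q$. A local or global character of $\K$ is conjugate-symplectic if its restriction to $\Q_v^\times$ or $\A^\times$ is $\eta_v$ or $\eta$. A superscript $S$ on an $L$-function removes the Euler factors at a finite set $S$ of primes.

For $d\geq1$, let $G_d=\U(d,d)$ be the unitary group over $\Q$ of the skew-hermitian matrix $\left(\begin{smallmatrix}0&-{\bf 1}_d\\{\bf 1}_d&0\end{smallmatrix}\right)$. Let $G_d(\Z_p)$ be the stabilizer of $(\mathcal O_\K\otimes\Z_p)^{2d}$. We give $G_d(\widehat\Z)$ volume $1$.

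The twist of $\Pi$ by the $n$-th power of a conjugate-symplectic Hecke character is regular algebraic and conjugate self-dual. Hence $\Pi$ is tempered at all finite places \cite[Theorem 1.2]{Car}, and its finite part is defined over $\Qb$ \cite{Clo}. So the Euler factors of $L(s,\Pi)$ take values in $\Qb^\times$ at $s=\frac12$. The same applies to conjugate-symplectic Hecke characters.

From \S\,\ref{SS:descent} to \S\,\ref{S:proof}, we fix $\Pi$ and $r$ as in Theorem \ref{T:main}.

\section{Auxiliary automorphic representations}\label{S:aux}

\subsection{Hecke characters}

For $\alpha\in\Q^\times$, let $\omega_\alpha=\otimes_v\omega_{\alpha,v}$ be the Weil representation of $\U(1)(\A)$ on $\mathcal S(\A)$ attached to the hermitian line of discriminant $\alpha$. We use a fixed additive character and a fixed splitting character. For a character $\xi$ of $\U(1)$, put $\xi_\K(z)=\xi(z/\bar z)$. We need two facts (see \cite{Rog}, \cite{HKS}, \cite{Yan}).
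\begin{itemize}
\item If $v$ does not split in $\K$, then each character of $\U(1)(\Q_v)$ occurs in $\omega_{\alpha,v}$ for one class of $\alpha$ in $\Q_v^\times/{\rm N}\K_v^\times$.
\item There is a conjugate-symplectic Hecke character $\mu$, determined by the splitting, with the following property. If an automorphic character $\xi$ occurs in a theta function $h\mapsto\sum_{x\in\Q}\omega_\alpha(h)\phi(x)$, then $L(\frac12,\mu^{-1}\xi_\K)\neq0$.
\end{itemize}

\begin{lemma}\label{L:Hecke}
Let $R$ be a finite set of non-split places containing $\infty$. For $v\in R$, let $\chi_v$ be a conjugate-symplectic character of $\K_v^\times$. There is a conjugate-symplectic Hecke character $\chi$ with these local components such that $L(\frac12,\chi)\neq0$.
\end{lemma}

\begin{proof}
By Hilbert's Theorem 90, we can write $\chi_v=\mu_v^{-1}\xi_{v,\K}$. By weak approximation, there is $\alpha$ such that $\omega_{\alpha,v}$ has a non-zero $\xi_v$-eigenvector $\phi_v$ for each $v\in R$. There is also $x_0\in\Q$ with $\prod_{v\in R}\phi_v(x_0)\neq0$.

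Let $\phi$ be the product of the $\phi_v$ with the characteristic function of a compact open neighborhood of $x_0$ in the adeles away from $R$. As this neighborhood shrinks to $x_0$, the sum $\sum_{x\in\Q}\phi(x)$ tends to $\prod_{v\in R}\phi_v(x_0)$ by dominated convergence. So we may assume that the theta function of $\phi$ is non-zero. Some character $\xi$ of the compact group $\U(1)(\Q)\backslash\U(1)(\A)$ occurs in it, and the component of $\xi$ at $v\in R$ is $\xi_v$. Take $\chi=\mu^{-1}\xi_\K$.
\end{proof}

\subsection{Descent to $\U(r-1,r-1)$}\label{SS:descent}

We recall Mok's multiplicity formula \cite[Theorems 2.5.1 and 2.5.2]{Mok}. The auxiliary results assumed there are supplied by \cite{AGIKMS} and \cite{HD}.

Let $\Sigma=\Sigma_0\boxplus\cdots\boxplus\Sigma_k$ be a sum of distinct conjugate-symplectic cuspidal representations of total degree $2d$. Let $A$ be the $\mathbb F_2$-vector space with basis $e_0,\dots,e_k$, and put $z=\sum_ie_i$. For non-split $v$, let $A_v$ be the $\mathbb F_2$-vector space with one basis vector $e_\phi$ for each isomorphism class $\phi$ of irreducible conjugate-symplectic summands of the parameter of $\Sigma_v$. For split $v$, put $A_v=0$. There is a map $A\to A_v$ sending $e_i$ to $\sum_\phi m_{i,\phi}e_\phi$, where $m_{i,\phi}$ is the multiplicity of $\phi$ in the parameter of $\Sigma_{i,v}$.

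The $L$-packet of $\Sigma_v$ on $G_d(\Q_v)$ is indexed by the characters of $A_v$ that are trivial on the image of $z$. A restricted tensor product of members of these packets occurs in the discrete spectrum if and only if the product of their characters is trivial on $A$.

Suppose that $\Sigma$ has weights $c_1>\cdots>c_{2d}$. A discrete series representation in the packet at $\infty$ is given by signs $\varepsilon_1,\dots,\varepsilon_{2d}$, which record the factor of $\U(d)\times\U(d)$ to which each $c_j$ is assigned. Its character takes the value
\begin{equation}\label{E:label}
\epsilon\,(-1)^j\varepsilon_j
\end{equation}
on the $j$-th basis vector, where the sign $\epsilon$ depends only on the Whittaker datum (see \cite{MR}).

\begin{prop}\label{P:descent}
There exist conjugate-symplectic Hecke characters $\chi_1,\dots,\chi_k$ with $L(\frac12,\chi_i)\neq0$, and a cuspidal automorphic representation $\Psi$ of $G_{r-1}(\A)$, with the following properties:
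\begin{itemize}
\item[(i)] The set of weights of $\Sigma=\Pi\boxplus\chi_1\boxplus\cdots\boxplus\chi_k$ is $\{\pm\frac32,\pm\frac52,\dots,\pm(r-\frac12)\}$, and $n+k=2r-2$.
\item[(ii)] $\Psi$ is everywhere tempered and has base change $\Sigma$.
\item[(iii)] $\Psi_\infty$ is the holomorphic discrete series with lowest $\U(r-1)\times\U(r-1)$-type $\det^r\boxtimes\det^{-r}$.
\end{itemize}
\end{prop}

\begin{proof}
The representation $\Pi$ is conjugate-symplectic, since its weights are distinct and lie in $\frac12+\Z$ \cite[Corollary 2.5.5]{Mok}. A conjugate-symplectic parameter of odd dimension has an irreducible conjugate-symplectic summand with odd multiplicity. So (2a) implies (2c), and we may assume (2b) or (2c). In case (2c), let $p_0$ be the prime in question. In both cases, choose a further inert prime $p_1$.

Let $b_1,\dots,b_k$ be the elements of the set in (i) that are not weights of $\Pi$. Then $k\geq2$ by the choice of $r$. By Lemma \ref{L:Hecke}, we can choose $\chi_i$ of weight $b_i$ with $L(\frac12,\chi_i)\neq0$. We can also require that at $p_1$, and at $p_0$ if it is defined, the components of the $\chi_i$ are distinct and do not occur in the parameter of $\Pi$. Put $\Sigma_0=\Pi$ and $\Sigma_i=\chi_i$.

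The holomorphic member $\Psi_\infty$ of the packet at $\infty$ assigns the positive weights to one factor and the negative weights to the other. Its lowest type is the one in (iii). Let $\nu$ be the pull-back of its character to $A$. We must obtain $\nu$ as a product of characters from the finite places.

At $p_1$, consider the characters that are trivial on the summands of $\Pi_{p_1}$ and take arbitrary values with product $1$ on the $\chi_{i,p_1}$. They give every character of $A$ that is trivial on $z$ and $e_0$. So we are done if $\nu(e_0)=1$.

A positive weight $a$ has position $j=r+\frac12-a$, and a negative weight $a$ has position $j=r-\frac32+|a|$. In both cases (\ref{E:label}) equals $\epsilon'(-1)^{|a|+1/2}$, with the same sign $\epsilon'$. Hence $\nu(e_0)=1$ in case (2b).

In case (2c), let $\phi$ be the given summand at $p_0$. Take the character of $A_{p_0}$ that is $-1$ on $e_\phi$ and on the basis vector of $\chi_{1,p_0}$, and $1$ on the other basis vectors. It is trivial on $z$ and equals $-1$ on $e_0$. Multiplying by it if necessary, we are reduced to the case $\nu(e_0)=1$.

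We obtain a discrete automorphic representation $\Psi$. It is tempered because $\Sigma$ is, and it is cuspidal by \cite[Theorem 4.3]{Wal}.
\end{proof}

\section{Arithmetic Hermitian modular forms}\label{S:forms}

\subsection{Rational structures}

Let $\HH_d$ be the set of $\tau=x+\sqrt{-1}\,y$ with $x,y$ hermitian of size $d$ and $y>0$. For $d\in\{r-1,r\}$ and $\gamma=\left(\begin{smallmatrix}*&*\\C&D\end{smallmatrix}\right)\in G_d(\R)$, put
\[
j(\gamma,\tau)=\det(\gamma)^{-r}\det(C\tau+D)^{2r}.
\]
Let $\mathcal M_d$ be the space of functions $F$ on $\HH_d\times G_d(\A_f)$ that are holomorphic in $\tau$, are right invariant under an open subgroup, and satisfy $F(\gamma\tau,\gamma g)=j(\gamma,\tau)F(\tau,g)$ for $\gamma\in G_d(\Q)$. Since $d\geq2$, Koecher's principle gives an expansion
\[
F(\tau,g)=\sum_{\beta\geq0}a_F(\beta,g)\,e^{2\pi\sqrt{-1}\,{\rm tr}(\beta\tau)}.
\]
We call $F$ arithmetic if all $a_F(\beta,g)$ are algebraic. The arithmetic forms define a $G_d(\A_f)$-stable $\Qb$-structure on $\mathcal M_d$ and on the subspace of cusp forms \cite[\S\S\,9--10]{Shi}.

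We regard a function $F(\tau,g)$ as the function $j(g_\infty,\sqrt{-1})^{-1}F(g_\infty\sqrt{-1},g_f)$ on $G_d(\A)$. Put
\[
\<F,F'\>=\int_{G_d(\Q)\backslash\HH_d\times G_d(\A_f)}F\,\overline{F'}\,\det(y)^{2r-2d}\,dx\,dy\,dg,
\]
where $dx$ and $dy$ are the Lebesgue measures in the matrix entries.

The arithmetic cusp forms in $\mathcal M_{r-1}$ form a semisimple admissible representation over $\Qb$. By Proposition \ref{P:descent}, it has an irreducible submodule $V$ with $V\otimes_{\Qb}\C\cong\Psi_f$.

\begin{lemma}\label{L:Shimura}
For every non-zero $\varphi\in V$ and every sufficiently large $S$, we have $\<\varphi,\varphi\>\sim L^S(\frac32,\Sigma)$.
\end{lemma}

\begin{proof}
The complex conjugate of $V$ and the contragredient of $V$ are irreducible admissible representations over $\Qb$ which become isomorphic over $\C$. So they are isomorphic over $\Qb$. By Schur's lemma, the restriction of $\<\,,\,\>$ to $V$ is a multiple of a $\Qb$-valued form. It therefore suffices to treat one $\varphi$.

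For an arithmetic cuspidal Hecke eigenform of weight $2r$ on $\U(d,d)$ with $r>d$, the value of the standard $L$-function at its rightmost critical point $r-d+\frac12$ lies in $\Qb\,\pi^\Z\<\varphi,\varphi\>$. This is Shimura's theorem \cite[Theorem 28.8]{Shi}; see also \cite{Ha21}. For $d=r-1$ the point is $\frac32$, where the Euler product converges absolutely and is non-zero.
\end{proof}

\subsection{Forms of canonical weight}

\begin{lemma}\label{L:period}
Let $F,F'\in\mathcal M_r$ be arithmetic, and assume that $\<F,F'\>$ converges absolutely. Then there exist a smooth variety $X$ over $\Qb$ of dimension $r^2$ and $\omega,\omega'\in H^0(X,\Omega_{X/\Qb}^{r^2})$ such that
\[
\<F,F'\>\sim\int_{X(\C)}\omega\wedge\overline{\omega'}\in\mathcal P,
\]
and the integral converges absolutely.
\end{lemma}

\begin{proof}
At a neat level fixing $F$ and $F'$, the domain of integration is a finite union of quotients $\Gamma\backslash\HH_r$. By the Baily--Borel theorem and the $\Qb$-structure on modular forms of all weights \cite[\S\,9]{Shi}, this union is $X(\C)$ for a smooth variety $X$ over $\Qb$. The rational functions over $\Qb$ on each component are the quotients of arithmetic forms of equal weight.

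The Jacobian of $\gamma$ on $\HH_r$ is $j(\gamma,\tau)^{-1}$. Put $N=r^2$ and $d\tau=\bigwedge d\tau_{ab}$. Then $\omega=(2\pi\sqrt{-1})^NF\,d\tau$ is a holomorphic $N$-form on $X(\C)$. On a given component, choose algebraically independent functions $u_i=h_i/h_0$ for $1\leq i\leq N$, where $h_0,\dots,h_N$ are arithmetic of some weight $l$. Then
\[
du_1\wedge\cdots\wedge du_N=(2\pi\sqrt{-1})^N\,h_0^{-N-1}\,W\,d\tau,
\]
where $W$ is the determinant with rows $(h_i)_i$ and $((2\pi\sqrt{-1})^{-1}\partial h_i/\partial\tau_{ab})_i$. Thus $W$ is a non-zero modular form of weight $(N+1)l+2r$ with algebraic Fourier coefficients. Hence
\[
\omega=\frac{Fh_0^{N+1}}{W}\,du_1\wedge\cdots\wedge du_N
\]
is algebraic and defined over $\Qb$. The same holds for the form $\omega'$ attached to $F'$.

For $d=r$, the power of $\det(y)$ in $\<F,F'\>$ is trivial. So $\<F,F'\>\sim\int\omega\wedge\overline{\omega'}$. The real and imaginary parts of $\omega\wedge\overline{\omega'}$ are algebraic forms on the Weil restriction of $X$ to $\Qb\cap\R$, whose set of real points is $X(\C)$. So the integral belongs to $\mathcal P$.
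\end{proof}

\section{Eisenstein series}\label{S:Eis}

\subsection{Two sections with disjoint supports}

Let $P=MN_P\subset G_r$ be the stabilizer of the line spanned by the first basis vector. We write elements of $M={\rm Res}_{\K/\Q}\mathbb G_m\times G_{r-1}$ as $(a,h)$. Let $w\in G_r(\Z)$ act by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ on the first and $(r+1)$-th basis vectors and fix the others. Conjugation by $w$ sends $(a,h)$ to $(\bar a^{-1},h)$.

For $\tau\in\HH_r$, let $\tau_1=x_1+\sqrt{-1}\,y_1\in\HH_{r-1}$ be its lower right block. Write
\begin{equation}\label{E:coord}
y=\begin{pmatrix}1&u\\0&{\bf 1}\end{pmatrix}\begin{pmatrix}t&0\\0&y_1\end{pmatrix}\begin{pmatrix}1&0\\{}^t\bar u&{\bf 1}\end{pmatrix},\qquad\text{so that}\quad dy=\det(y_1)^2\,dt\,du\,dy_1 .
\end{equation}
For $g\in N_P(\A_f)(a,h)G_r(\widehat\Z)$, put $H(\tau,g)=t\,|a|$.

Let $I$ be the space of smooth functions $\Phi:G_r(\A_f)\to V$ such that
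\[
\Phi(n(a,h)g)=|a|^r\,h\cdot\Phi(g),\qquad n\in N_P(\A_f),\quad (a,h)\in M(\A_f).
\]
For $\Phi\in I$ and $s\in\C$, define
\[
\Phi_s(\tau,g)=\Phi(g)(\tau_1,1)\cdot H(\tau,g)^{s-1/2}.
\]
The modulus character of $P$ is $|a|^{2r-1}$. So $\Phi_s$ is a flat section of the normalized induced representation ${\rm Ind}_{P(\A)}^{G_r(\A)}(|\ |^s\otimes\Psi)$. The function $\Phi_{1/2}$ is holomorphic in $\tau$ and has algebraic Fourier coefficients.

Let $E(\Phi_s)$ be the Eisenstein series attached to $\Phi_s$. Since $\Psi$ is cuspidal, its constant terms along proper standard parabolic subgroups other than $P$ vanish. The constant term along $P$ is
\begin{equation}\label{E:constant}
\Phi_s+M(s)\Phi_s,\qquad M(s)\Phi_s(g)=\int_{N_P(\A)}\Phi_s(wng)\,dn
\end{equation}
(see \cite[II.1.7]{MW}). Here $N_P(\Q)\backslash N_P(\A)$ has volume $1$. So $dn$ is an algebraic multiple of the product of the Lebesgue measure and the measures giving $N_P(\Z_p)$ volume $1$.

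Fix a non-zero $\varphi\in V$. Fix a non-empty finite set $S$ of primes as in Lemma \ref{L:Shimura}, such that for $p\notin S$ the field $\K$ is unramified at $p$ and $\varphi$ is fixed by $G_{r-1}(\Z_p)$. Let $U\subset\prod_{p\in S}G_r(\Z_p)$ be a principal congruence subgroup, of level divisible by every $p\in S$. We take it so small that it has an Iwahori decomposition with respect to $P$ and that $U\cap M$ fixes $\varphi$. Put $K^S=\prod_{p\notin S}G_r(\Z_p)$. Define $\Phi,\Phi'\in I$ as follows:
\begin{itemize}
\item $\Phi$ is supported on $P(\A_f)wUK^S$ and equals $\varphi$ on $wUK^S$;
\item $\Phi'$ is supported on $P(\A_f)UK^S$ and equals $\varphi$ on $UK^S$.
\end{itemize}
The two supports are disjoint, because $w$ does not stabilize the first coordinate line modulo a prime in $S$.

\subsection{The intertwining operator}

\begin{lemma}\label{L:arch}
The operator $M_\infty(s)$ takes the archimedean component of $\Phi_s$ to $c_\infty(s)$ times that of $\Phi_{-s}$, where
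\[
c_\infty(s)=C_\infty\cdot\frac{2^{1-2s}\,\pi\,\Gamma(2s)}{\Gamma(s+\frac12+r)\,\Gamma(s+\frac12-r)}\cdot\prod_{i=1}^{r-1}\frac{\pi^2}{s^2-(i+\frac12)^2}
\]
for some $C_\infty\in\Qb^\times$. In particular, $c_\infty(\frac12)=0$ and $c_\infty'(\frac12)\sim1$.
\end{lemma}

\begin{proof}
The function $h\mapsto j(h,\sqrt{-1})^{-1}$ on $G_{r-1}(\R)$ generates a copy of $\Psi_\infty$. On the left, it transforms under the diagonal torus $(\C^\times)^{r-1}$ by $\prod_i(z_i\bar z_i)^r$. The square root of the modulus character of the Borel subgroup is $\prod_i(z_i\bar z_i)^{r-i-1/2}$. So $\Psi_\infty$ embeds in the principal series with exponents $\lambda_i=i+\frac12$.

By induction in stages, our section is the vector of one-dimensional type $\det^r\boxtimes\det^{-r}$ in the principal series of $G_r(\R)$ with exponents $(s,\lambda_1,\dots,\lambda_{r-1})$. The operator $M_\infty(s)$ is a composite of rank one operators, one for each root in $N_P$. Each of them acts on this type by a scalar.

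There are $2r-2$ short roots in $N_P$. For these the rank one group is $\SL_2(\C)$, the type is trivial on ${\rm SU}(2)$, and the scalars are
\[
\int_\C(1+z\bar z)^{-(s\pm\lambda_i)-1}\,dz=\frac{\pi}{s\pm\lambda_i}.
\]
For the long root the group is $\SL_2(\R)$ and the type has weight $2r$. Up to sign, the scalar is
\[
\int_\R(1+\sqrt{-1}\,x)^{-s-\frac12-r}(1-\sqrt{-1}\,x)^{-s-\frac12+r}\,dx=\frac{2^{1-2s}\,\pi\,\Gamma(2s)}{\Gamma(s+\frac12+r)\,\Gamma(s+\frac12-r)}.
\]
This proves the formula. At $s=\frac12$, the factor $\Gamma(s+\frac12-r)^{-1}$ has a simple zero with derivative $\pm(r-1)!$. All other factors lie in $\Qb^\times\pi^\Z$.
\end{proof}

For $p\notin S$, we use the Gindikin--Karpelevich formula (see \cite[Chapter 4]{Sha}). The product of the operators $M_p(s)$ acts on the spherical vector by
\begin{equation}\label{E:GK}
c^S(s)=\frac{L^S(s,\Sigma)\,\zeta^S(2s)}{L^S(s+1,\Sigma)\,\zeta^S(2s+1)}.
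\end{equation}
Since $L(\frac12,\Pi)=0$, the function $c^S$ is holomorphic at $s=\frac12$.

A section with our archimedean component is determined by a function $G_r(\widehat\Z)\to V\otimes\C$. We pair two such sections by
\[
(\Phi_1,\Phi_2)=\int_{G_r(\widehat\Z)}\<\Phi_1(k),\Phi_2(k)\>\,dk .
\]

\begin{lemma}\label{L:pairing}
We have $(\Phi,\Phi')=0$, and there is $C\in\Qb^\times$ such that
\[
(M(s)\Phi_s,\Phi')=C\,c_\infty(s)\,c^S(s)\,\<\varphi,\varphi\>.
\]
\end{lemma}

\begin{proof}
The first assertion holds because the supports are disjoint. For the second, it remains to compute at $S$. Put $\Q_S=\prod_{p\in S}\Q_p$.

By the Iwahori decomposition, $P(\Q_S)wU=P(\Q_S)w(U\cap N_P)$. Hence for $n\in N_P(\Q_S)$, the element $wn$ lies in the support of $\Phi$ if and only if $n\in U$. The intertwining integral at $S$ is therefore right $U$-invariant, with value ${\rm vol}(U\cap N_P)\,\varphi$ at the identity for every $s$.

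The restriction of $\Phi'$ to $G_r(\widehat\Z)$ is supported on $(P(\A_f)\cap G_r(\widehat\Z))UK^S$. The integrand in the pairing is constant on this set, because $P(\A_f)\cap G_r(\widehat\Z)$ acts on both factors by the same unitary operators. The set has positive rational volume, and the formula follows.
\end{proof}

\subsection{Algebraicity of the Eisenstein series}

\begin{prop}\label{P:alg}
The series $E(\Phi_s)$ and $E(\Phi'_s)$ are holomorphic at $s=\frac12$. Their values $E$ and $E'$ at this point are arithmetic elements of $\mathcal M_r$, with constant terms $\Phi_{1/2}$ and $\Phi'_{1/2}$ along $P$.
\end{prop}

\begin{proof}
As $\Psi$ is tempered, every local operator $M_v(s)$ is holomorphic for ${\rm Re}(s)>0$. Since $c^S$ is holomorphic at $s=\frac12$, and remains so when $S$ is enlarged, $M(s)$ is holomorphic there on all flat sections. So are the Eisenstein series, because their poles are those of their constant terms \cite[IV.1]{MW}.

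At $s=\frac12$, the formation of Eisenstein series therefore commutes with the action of the Lie algebra. The function $\Phi_{1/2}$ is holomorphic in $\tau$, so $E\in\mathcal M_r$. By Lemma \ref{L:arch} we have
\begin{equation}\label{E:vanish}
M(\tfrac12)\Phi_{1/2}=M(\tfrac12)\Phi'_{1/2}=0 .
\end{equation}
With (\ref{E:constant}), this gives the constant terms.

Let $\mathcal E\subset\mathcal M_r$ be the space of forms of level $UK^S$ with the same Hecke eigenvalues outside $S$ as $E$. These eigenvalues are algebraic, since they are those of $\Phi\in I$. So $\mathcal E$ is spanned by arithmetic forms.

We claim that $\mathcal E$ contains no non-zero cusp form. Otherwise there is an irreducible cuspidal representation $\rho$ of $G_r(\A)$ with two properties:
\begin{itemize}
\item $\rho_\infty$ has non-zero relative Lie algebra cohomology of Hodge type $(r^2,0)$ with trivial coefficients;
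\item the Satake parameters of $\rho$ outside $S$ are those of $\Sigma\boxplus|\ |^{1/2}\boxplus|\ |^{-1/2}$.
\end{itemize}
By \cite[Theorem 2.5.2]{Mok}, $\rho$ lies in the packet of an Arthur parameter. By \cite[Theorem 4.4]{JS}, this parameter is $\Sigma\boxplus({\bf 1}\boxtimes S_2)$, where $S_2$ is the standard representation of $\SL_2$.

By \cite{AMR}, the packet at $\infty$ is the Adams--Johnson packet. Its members are the modules $A_{\mathfrak q}(0)$, where $\mathfrak q$ is a $\theta$-stable parabolic subalgebra with blocks of sizes $(1^{r-1},2,1^{r-1})$. Thus $\mathfrak q$ stabilizes a flag in $\C^r\oplus\C^r$ that is compatible with this decomposition and has no member of dimension $r$.

Let $\mathfrak u$ be the nilradical of $\mathfrak q$. Let $\mathfrak p^\pm$ be the two off-diagonal blocks of ${\rm End}(\C^r\oplus\C^r)$, and put $R^\pm=\dim(\mathfrak u\cap\mathfrak p^\pm)$. By \cite{VZ}, the cohomology of $A_{\mathfrak q}(0)$ has Hodge types $(R^++i,R^-+i)$ with $i\geq0$. So type $(r^2,0)$ forces $\mathfrak p^+\subset\mathfrak u$. Then one of the two summands $\C^r$ is a member of the flag. This contradiction proves the claim.

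The constant term of $F\in\mathcal M_r$ along $P$ is the part of its Fourier expansion with $\beta_{11}=0$. Every singular $\beta\geq0$ is $\GL_r(\K)$-equivalent to one with $\beta_{11}=0$. So a form with zero constant term along $P$ is cuspidal. By the claim, the constant term map is injective on $\mathcal E$.

Write $E=\sum_iz_iF_i$ with $F_i\in\mathcal E$ arithmetic and $z_1=1,z_2,\dots$ linearly independent over $\Qb$. The constant term of $E$ has algebraic coefficients. Hence the constant term of $F_i$ vanishes for $i>1$, and $E=F_1$ is arithmetic. The same proof applies to $E'$.
\end{proof}

\section{Proof of main result}\label{S:proof}

\subsection{The inner product of the two Eisenstein series}

\begin{prop}\label{P:inner}
The integral $\<E,E'\>$ converges absolutely, and
\[
\<E,E'\>\sim\<\varphi,\varphi\>\cdot\frac{(L^S)'(\frac12,\Sigma)}{L^S(\frac32,\Sigma)} .
\]
\end{prop}

\begin{proof}
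Let $\Lambda^T$ be Arthur's truncation operator \cite{Art} for a sufficiently regular parameter, which cuts off the constant term along $P$ at $H=T$. By Proposition \ref{P:alg}, we have $E=\Lambda^TE+\Theta$. Here $\Theta$ is the sum over $P(\Q)\backslash G_r(\Q)$ of the translates of ${\bf 1}_{H>T}\,\Phi_{1/2}$.

The function $\Lambda^TE$ is rapidly decreasing, and $\Lambda^T$ is a self-adjoint projection. So $\<\Lambda^TE,E'\>$ converges absolutely and equals $\<\Lambda^TE,\Lambda^TE'\>$.

We show that $\<\Theta,E'\>$ converges absolutely and is zero. By unfolding, the integral of $|\Theta E'|$ is at most
\begin{equation}\label{E:unfold}
\int_{P(\Q)\backslash\{H>T\}}|\Phi_{1/2}|\cdot|E'|\,dx\,dy\,dg .
\end{equation}
On the support of $\Phi_{1/2}$ we have $\Phi'_{1/2}=0$. So we may replace $E'$ by $E'-\Phi'_{1/2}$, which is the part of its Fourier expansion with $\beta_{11}>0$.

Modulo $UK^S$, the domain in (\ref{E:unfold}) is covered by finitely many sets of the following kind: $g$ is fixed, $x$ and $u$ are bounded, $\tau_1$ lies in a Siegel set, and $t\geq t_0>0$. On such a set $y\geq\delta\,{\bf 1}$ for some $\delta>0$. By (\ref{E:coord}), we also have ${\rm tr}(\beta y)\geq\beta_{11}t$ for $\beta\geq0$. The indices $\beta$ lie in a lattice, so the positive values of $\beta_{11}$ are at least some $\delta'>0$. Hence
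\[
|E'-\Phi'_{1/2}|\leq e^{-\pi\delta't}\sum_\beta|a_{E'}(\beta,g)|\,e^{-\pi\delta\,{\rm tr}\beta}\ll e^{-\pi\delta't}.
\]
The function $\Phi_{1/2}$ is a cusp form in $\tau_1$, so it decays exponentially on the Siegel set. Thus (\ref{E:unfold}) is finite. We may now unfold $\<\Theta,E'\>$ and integrate over $N_P(\Q)\backslash N_P(\A)$ first. This replaces $E'$ by $\Phi'_{1/2}$, and the integrand vanishes identically. Therefore $\<E,E'\>$ converges absolutely, and
\[
\<E,E'\>=\<\Lambda^TE,\Lambda^TE'\>.
\]

For real $s\neq s'$ near $\frac12$, the Maass--Selberg relation (\cite[\S\,4]{Art}, \cite[IV.2]{MW}) reads
\begin{align*}
C_0^{-1}\<\Lambda^TE(\Phi_s),\Lambda^TE(\Phi'_{s'})\>
&=\frac{T^{s+s'}}{s+s'}(\Phi,\Phi')+\frac{T^{s-s'}}{s-s'}(\Phi,M(s')\Phi'_{s'})\\
&\quad+\frac{T^{s'-s}}{s'-s}(M(s)\Phi_s,\Phi')-\frac{T^{-s-s'}}{s+s'}(M(s)\Phi_s,M(s')\Phi'_{s'}).
\end{align*}
The constant $C_0>0$ compares our measures on $G_r$ and $G_{r-1}$. It is algebraic, for the following reason. By (\ref{E:coord}), $dx\,dy$ is the product of $dt$, the Petersson measure $\det(y_1)^2dx_1dy_1$, and the Lebesgue measure in the remaining coordinates. These range over a compact quotient of $N_P(\R)$ of algebraic volume.

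Put $s'=\frac12$. By Lemma \ref{L:pairing} and (\ref{E:vanish}), only the third term survives. Letting $s$ tend to $\frac12$, we get
\[
\<E,E'\>=-C_0\,C\,\<\varphi,\varphi\>\lim_{s\to1/2}\frac{c_\infty(s)\,c^S(s)}{s-\frac12}.
\]
By Lemma \ref{L:arch}, the function $c_\infty(s)\zeta^S(2s)/\zeta^S(2s+1)$ is holomorphic at $s=\frac12$, with value in $\Qb^\times\pi^\Z$. The proposition now follows from (\ref{E:GK}) and $L^S(\frac12,\Sigma)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

By Proposition \ref{P:inner} and Lemma \ref{L:Shimura}, we have $\<E,E'\>\sim(L^S)'(\frac12,\Sigma)$. The Euler factors at $S$ take values in $\Qb^\times$ at $s=\frac12$, and $L(\frac12,\Pi)=0$. Hence
\[
\<E,E'\>\sim L'(\tfrac12,\Pi)\prod_{i=1}^kL(\tfrac12,\chi_i).
\]
Let $b_i$ be the weight of $\chi_i$. By Damerell's theorem \cite{Dam}, $L(\frac12,\chi_i)\in\Qb\,\pi^{1/2-|b_i|}\,\Omega_\K^{2|b_i|}$. These values are non-zero by construction. Moreover,
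\[
2\sum_i|b_i|=2\,(3+5+\cdots+(2r-1))-2\sum_i|a_i|=e .
\]
So $L'(\frac12,\Pi)\sim\Omega_\K^{-e}\<E,E'\>$. By Propositions \ref{P:alg} and \ref{P:inner}, Lemma \ref{L:period} applies to $E$ and $E'$. This gives the integral formula.

Finally, an elliptic curve over $\Qb$ with complex multiplication by $\K$ has a de Rham class over $\Qb$ on which $\K$ acts through the conjugate embedding. By Legendre's relation, the non-zero periods of this class lie in $\Qb^\times\pi\,\Omega_\K^{-1}$. Thus $\Omega_\K^{-1}\in\PP$, and hence $L'(\frac12,\Pi)\in\PP$. \qed

\section{Applications to symmetric powers}\label{S:app}

Let $f$ be a non-CM newform of weight $\kappa\geq2$ with trivial nebentypus, so that $\kappa$ is even. By Newton and Thorne \cite{NT}, $\Sym^n(f)$ corresponds to a self-dual unitary cuspidal representation of $\GL_{n+1}(\A)$. Let $\Pi_n$ be its base change to $\K$.

The Galois representation attached to $\Sym^n(f)$ remains irreducible on every open subgroup \cite{Rib}. So it is not isomorphic to its twist by $\eta$, and $\Pi_n$ is cuspidal by \cite[Chapter 3]{AC}. We have $\Pi_n^c\cong\Pi_n\cong\Pi_n^\vee$. The component at $\infty$ is induced from the characters $(z/\bar z)^{j(\kappa-1)/2}$ for $j=-n,-n+2,\dots,n$.

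\subsection{Odd symmetric powers}

\begin{proof}[Proof of Theorem A]
Let $\K$ be the field attached to $\eta$, and take $\Pi=\Pi_n$. Since $n$ and $\kappa-1$ are odd, the weights lie in $\frac12+\Z$. Condition (1) of Theorem \ref{T:main} holds because $\kappa\geq4$. Condition (2b) holds because the weights are symmetric. We have
\[
L(s,\Pi)=L(s+m-\tfrac12,\Sym^n(f))\cdot L(s+m-\tfrac12,\Sym^n(f)\otimes\eta).
\]
So condition (3) holds, and $L'(\frac12,\Pi)$ is the product in the statement. This proves the first assertion.

Suppose $\kappa\geq6$. Chen's theorem \cite[Theorem A]{Che}, in the twisted form of \cite[\S\,5.4]{Che}, gives
\[
L(m,\Sym^n(f)\otimes\eta)\in\Qb\,\pi^\Z\,c^{-(-1)^m}(\Sym^n(f)).
\]
This proves the second assertion.
\end{proof}

\begin{rmk}
Theorem \ref{T:main} applies to $\Pi_n$ whichever of the two factors vanishes. If $f$ has level $1$ and $n\equiv1\pmod4$, the root number of $\Pi_n$ is $\eta(-1)^{(n+1)/2}=-1$ for every $\K$. For instance, the central derivative of the $L$-function of $\Sym^{4j+1}(\Delta)$ over any imaginary quadratic field belongs to $\PP$, for all $j\geq0$.
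\end{rmk}

\subsection{Even symmetric powers}

\begin{proof}[Proof of Theorem B]
The unitary representation attached to $g$ is induced from a Hecke character $\chi$ of an imaginary quadratic field $\K$, of weight $\frac{\ell-1}{2}$. Since $g$ has trivial nebentypus, $\ell$ is even and $\chi$ is conjugate-symplectic.

Take $\Pi=\Pi_n\otimes\chi$. It is cuspidal and conjugate self-dual, of odd degree $n+1$. Its weights are $\frac12(\ell-1+j(\kappa-1))$ for even $j$ with $|j|\leq n$. They lie in $\frac12+\Z$, and by hypothesis they have absolute value at least $\frac32$. So conditions (1) and (2a) hold. Since
\[
L(s,\Pi)=L(s+m-\tfrac12,\Sym^n(f)\times g),
\]
the assertion follows from Theorem \ref{T:main}.
\end{proof}

\end{document}
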